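# Quenched exponents and exceptional times for percolation on random triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study site percolation on a fixed sample of the Uniform Infinite Planar Triangulation. We prove that, almost surely, the critical one-arm probability at distance $r$ is $r^{-5/8+o(1)}$ and the percolation probability is $(p-1/2)^{5/8+o(1)}$. The latter exponent differs from the value $1/2$ obtained by averaging over the triangulation. We then prove that critical dynamical percolation has exceptional times, at which an infinite cluster exists, and that they form a set of Hausdorff dimension $3/8$.

## 1 Introduction

The known critical exponents of percolation on random triangulations are *annealed*: they describe probabilities averaged over the lattice. We determine here the *quenched* one-arm and off-critical exponents, which describe percolation on almost every lattice, and find that averaging gives a different answer. We then treat dynamical percolation on this lattice.

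**The UIPT.** Let $T$ be the Uniform Infinite Planar Triangulation of Angel & Schramm [AS03], the local limit of large uniform rooted triangulations. Loops and multiple edges are allowed. Let $\rho$ be the origin of the root edge. The *hull* $H_r$ consists of the faces incident to a vertex at distance less than $r$ from $\rho$, together with the finite components of their complement. Its boundary $\partial H_r$ is a simple cycle at distance $r$ from $\rho$. The symbols $\mathbb P,\mathbb E$ refer to the law of $T$.

**Percolation.** Given $T$, color each vertex black with probability $p$ and white otherwise, independently. Write $\mathbf P_p$ for this conditional law, and $\mathbf P=\mathbf P_{1/2}$. With $\leftrightarrow$ standing for connection by a black path, set
$$\pi(r)=\mathbf P(\rho\leftrightarrow\partial H_r),\qquad \theta(p)=\mathbf P_p(\rho\leftrightarrow\infty).$$
Both are functions of $T$.

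Angel [Ang03] showed that the critical point is $1/2$. Curien & Kortchemski [CK15] computed the perimeter exponent of critical clusters and proved that their boundaries converge to a stable looptree. Other annealed exponents were found in [BCM19]. Ménard [Mén23] computed $\mathbb E[\theta(p)]$ exactly and obtained
$$\mathbb E[\theta(p)]\sim c\,(p-1/2)^{1/2}\qquad\text{as }p\downarrow1/2 .$$
This is the exponent predicted by the KPZ relation. Our first result shows that it does not describe a typical triangulation.

**Theorem 1.1 (Quenched exponents).** *Almost surely,*
$$\lim_{r\to\infty}\frac{\log \pi(r)}{\log r}=-\frac58\qquad\text{and}\qquad \lim_{p\downarrow1/2}\frac{\log\theta(p)}{\log(p-1/2)}=\frac58 .$$

A distinction between typical and averaged exponents on frozen random lattices has been discussed in physics, see Janke & Johnston [JJ99]. We know of no earlier rigorous determination of a quenched percolation exponent on the UIPT.

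**Dynamical percolation.** Keep $T$ fixed and resample each color at rate $1$, starting from $\mathbf P$. This gives a stationary process $(\omega_t)$, introduced for general graphs by Häggström, Peres & Steif [HPS97]. A time $t$ is *exceptional* if $\omega_t$ has an infinite black cluster. Any fixed time is almost surely not exceptional. On the triangular lattice, exceptional times exist by a theorem of Schramm & Steif [SS10], and their dimension is $31/36$ by a theorem of Garban, Pete & Schramm [GPS10].

**Theorem 1.2 (Exceptional times).** *Almost surely, critical dynamical percolation on the UIPT has exceptional times, and they form a set of Hausdorff dimension $3/8$.*

Here is a heuristic for these values. In a conformal embedding of $T$, multiplying the radius of a hull by $K$ typically multiplies its Euclidean size by $K^{6+o(1)}$. The Euclidean one-arm exponent is $5/48$, and $6\cdot 5/48=5/8$. Annealed probabilities are instead dominated by rare triangulations, in which the Euclidean size grows more slowly. At distance $r$, the width of the critical window and the relaxation time of the dynamics are both of order $1/r$. This suggests the off-critical exponent $5/8$ and the dimension $1-5/8$.

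The closest earlier work is that of Holden & Sun [HS23], who proved the quenched convergence of percolation on triangulations to $\mathrm{CLE}_6$. Their proof uses a dynamics restricted to macroscopic pivotal vertices, together with the continuum mixing theorem of Garban, Holden, Sepúlveda & Sun [GHSS21]. These results are our main external input. They concern one macroscopic scale and give no rate of convergence, whereas our theorems involve all scales, including those at which $T$ is atypical.

**Strategy and organization of the paper.** In Section 2, we cut $T$ into annuli and show that they are nearly independent. In Section 3, we study one annulus. In particular, a comparison of Dirichlet forms turns the result of [HS23] into sharp noise sensitivity for the unrestricted dynamics. In Section 4, we bound the cost of crossing an atypical annulus by covering it with small typical ones. Section 5 proves the theorems; there a Fourier recursion improves estimates with a loss $r^{o(1)}$ into a bound that is uniform in $r$. Section 6 contains comments and conjectures, and two computations are deferred to the appendix.

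## 2 Decomposition of the UIPT into annuli

### 2.1 Hulls and annuli

Radii are rounded to integers, and $C,c$ denote positive constants that may change from line to line. We identify a hull with its vertex set and put $A(r,R)=H_R\setminus H_r$. A quantity is *determined by* $A(r,R)$ if it is a function of the triangulation between $\partial H_r$ and $\partial H_R$. Using only edges of $H_R$, define two events:

- $\mathsf{Cross}(r,R)$: a black path in $A(r,R)$ joins a neighbor of $H_r$ to $\partial H_R$;
- $\mathsf{Circ}(r,R)$: a black cycle in $A(r,R)$ surrounds $\rho$.

By planar duality, $\mathsf{Cross}(r,R)$ fails if and only if a white cycle in $A(r,R)$ surrounds $\rho$. Thus $\mathbf P(\mathsf{Circ})=1-\mathbf P(\mathsf{Cross})$.

For an oriented edge $e$, we write $H_r(e)$, $A_e(r,R)$ and so on for the same objects in $T$ rerooted at $e$. The *volume* $|V|$ of a vertex set $V$ is the number of oriented edges with origin in $V$, and we say that these edges belong to $V$. Let $B_r$ be the ball of radius $r$ around $\rho$. We fix an infinite geodesic ray $\mathfrak g$ from $\rho$. The function $v\mapsto\min\{r:v\in H_r\}$ is $1$-Lipschitz, and on $\mathfrak g$ it equals the distance to $\rho$.

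Let $L_r$ be the length of $\partial H_r$, with $L_0=1$. We use three known facts.

**(F1)** [Kri05, CLG19] Given $L_r$, the complement of $H_r$ is independent of $H_r$. With $h(q)=4^{-q}\binom{2q}{q}$,
$$\mathbb P(L_{r+m}=q\mid L_r=l)=\frac{h(q)}{h(l)}\,[x^l]\,g_m(x)^q,\qquad g_m(x)=1-\Big(m+\frac1{\sqrt{1-x}}\Big)^{-2}.$$
In particular,
$$\mathbb P(L_R=q)=\frac{2q\,h(q)}{(R+1)^3}\Big(1-\frac1{(R+1)^2}\Big)^{q-1}.\tag{2.1}$$

**(F2)** For every $a<3/2$, we have $\sup_r\mathbb E[(|H_r|/r^4)^a]<\infty$. This follows from the explicit generating function of the hull volume in [Mén18, Theorem 1], together with Euler's formula.

**(F3)** Being a local limit of uniformly rooted maps, $T$ satisfies the mass transport principle: $\mathbb E\sum_e F(T,e_0,e)=\mathbb E\sum_eF(T,e,e_0)$ for $F\ge0$, where $e_0$ is the root edge and $e$ ranges over oriented edges.

### 2.2 Independence of scales

The following consequence of (F1) is proved in the appendix.

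**Lemma 2.1.**

1. *Fix an even integer $K$. Let $X_k\ge0$ be determined by $A(K^k/2,K^{k+1})$, with $\sup_k\mathbb E[X_k^{1.1}]<\infty$. Then $\sum_{k\le n}(X_k-\mathbb EX_k)=o(n)$ almost surely.*
2. *There is a function $\psi$, with $\psi(\varepsilon)\to0$ as $\varepsilon\to0$, such that the following holds. If each event $E_j$ is determined by $A(4^j,2\cdot4^j)$ and has probability at most $\varepsilon$, then $\mathbb P(\bigcap_{j\in J}E_j)\le\psi(\varepsilon)^{\#J}$ for every finite set $J$.*

### 2.3 Counting atypical edges

**Lemma 2.2.** *Let $\mathcal P$ be a property of rooted triangulations. For $r,N\ge1$, the probability that $(T,e)$ has property $\mathcal P$ for at least $N$ edges $e$ of $B_r$ is at most $C\,(r^4\,\mathbb P(\mathcal P)/N)^{0.59}$.*

*Proof.* If $|B_{2r}|\le xr^4$, then $|B_r(e)|\le xr^4$ for every edge $e$ of $B_r$. By (F3), the expected number of edges to be counted, on this event, is at most $xr^4\,\mathbb P(\mathcal P)$. By (F2), the probability in the statement is therefore at most $Cx^{-1.49}+xr^4\,\mathbb P(\mathcal P)/N$. Optimize over $x$. ∎

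## 3 Crossing one annulus

This section proves the following proposition.

**Proposition 3.1.**

1. *For every $\varepsilon>0$,*
$$\lim_{K\to\infty}\limsup_{r\to\infty}\ \mathbb P\Big(\Big|\frac{\log\mathbf P(\mathsf{Cross}(r,Kr))}{\log K}+\frac58\Big|>\varepsilon\Big)=0 .$$
*Moreover, the variables $1/\mathbf P(\mathsf{Circ}(r,2r))$, $\ \operatorname{diam}(H_{2r})/r$ and $r^4/\#A(r,2r)$ are tight over $r\geq1$.*
2. *Fix $K\geq 2$. If $rt_r\to\infty$, then the covariance given $T$ of the events $\{\omega_0\in\mathsf{Cross}(r,Kr)\}$ and $\{\omega_{t_r}\in\mathsf{Cross}(r,Kr)\}$ tends to $0$ in probability.*
3. *Fix $K\ge4$. If $\delta_r\geq 0$ and $r\delta_r\to0$, then*
$$\mathbf P_{1/2+\delta_r}(\mathsf{Cross}(r,Kr))\le\mathbf P(\mathsf{Cross}(r,Kr/2))+o(1),$$
*where the error tends to $0$ in probability.*

### 3.1 Boltzmann disks

Let $M_\ell$ be a critical Boltzmann triangulation of the $\ell$-gon, with weight $(12\sqrt3)^{-1}$ per inner vertex. Its boundary is colored black. Rescale distances by $\ell^{-1/2}$ and volumes by $\ell^{-2}$. A coloring is recorded by its interfaces, which are loops oriented according to the colors on their two sides. Convergence below is in the Gromov–Hausdorff–Prokhorov sense, jointly with the boundary curve and with uniform convergence of the macroscopic loops.

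**Theorem 3.2 (Holden & Sun [HS23, Theorem 1.6 and Section 3]).**

(a) *For every $k$, the map $M_\ell$ with $k$ independent critical colorings converges in law to the Brownian disk, realized as a $\sqrt{8/3}$-Liouville quantum gravity disk with field $\mathbf h$, carrying $k$ independent copies of $\mathrm{CLE}_6$ that are independent of $\mathbf h$.*

(b) *Call a vertex $\varepsilon$-pivotal if, among the loops created or destroyed by flipping it, at least three enclose a rescaled volume at least $\varepsilon$. Resample each vertex at rate $c\ell^{-1/2}$, but only while it is $\varepsilon$-pivotal. As $\ell\to\infty$, the map and its configurations at integer times converge jointly in law. As $\varepsilon\to0$ along a sequence, these limits converge to $(\mathbf h,(\Gamma_i)_{i\ge0})$, where, given $\mathbf h$, the sequence $(\Gamma_i)$ is a stationary ergodic sequence of $\mathrm{CLE}_6$'s.*

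The theorem is proved for loopless triangulations. It transfers to our model because $M_\ell$ is obtained from its loopless core by attaching microscopic pieces at single vertices and duplicating edges; see [AHS20] and [HS23, Remark 1.7]. In (b), only vertices of the core are updated.

Let $M_\ell^\bullet$ be the Boltzmann disk with a marked oriented edge. It converges to the Brownian disk weighted by its area, with a point sampled from the area measure [LGMD24]. We define hulls around the marked edge, filling in all components but that of the boundary.

On the event that $H_R$ avoids the boundary, its law has density $(1+O(1/\ell))\,\ell/(\ell+L_R)$ with respect to its law in $T$. Given $H_R$, the rest of the disk is a Boltzmann triangulation with two disjoint simple boundaries [LGMD24, Section 2.1]. By (2.1), the two laws of $H_R$ are at total variation distance $O(R^2/\ell)$.

It therefore suffices to prove Proposition 3.1 in $M^\bullet_\ell$ with $\ell=\lfloor\lambda r^2\rfloor$, letting $r\to\infty$ and then $\lambda\to\infty$. We work on the event that $H_{Kr}$ avoids the boundary.

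### 3.2 Critical crossings

We first check that crossing events pass to the limit in Theorem 3.2. For a point $x$, let $\varrho(x)$ be the largest $s$ such that some path from $x$ to the boundary stays at distance at least $s$ from the marked point. Up to a bounded error in $s$, we have $H_s=\{\varrho\le s\}$. The rescaled function $\varrho$ converges uniformly to its continuum analog.

Among the loops that surround the marked point and on which $\varrho>s$, let $\Lambda$ be the innermost. If there is none, let $\Lambda$ be the boundary, with black on its inner side. Consider the outer boundary of a black cluster that meets $H_s$: it either meets $H_s$ or equals $\Lambda$. Hence, up to bounded errors in the radii, $\mathsf{Cross}(s,S)$ holds if and only if one of the following occurs:

- some loop has $\min\varrho\le s$ and $\max\varrho\ge S$;
- $\Lambda$ has black on its inner side, and $\max_\Lambda\varrho\ge S$.

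This criterion involves finitely many macroscopic loops. It depends on their extreme values of $\varrho$, their orientations, and the points that they surround.

The property of surrounding a point passes to the limit as a winding number. Indeed, send each vertex to a nearby point of the limit disk and extend this map over the triangles by interpolation. The resulting map has degree one, and preimages of points have vanishing diameter. It therefore preserves the winding number of a loop around a point at macroscopic distance.

For all but countably many $\lambda$, almost surely no limit loop has an extreme value of $\varrho$ equal to one of the two rescaled radii. For such $\lambda$, the indicator of $\mathsf{Cross}(r,Kr)$ converges jointly in Theorem 3.2, for every coloring that appears there.

*Proof of Proposition 3.1(1).* By Theorem 3.2(a), all moments of $\mathbf P(\mathsf{Cross}(r,Kr))$ converge. So this variable converges in law to the conditional probability $\Pi$ of the limit event, given the pointed surface.

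Apply the same criterion to the triangular lattice, whose loops also converge to $\mathrm{CLE}_6$ [CN06]. It shows that $\Pi$ is the limiting lattice crossing probability of the planar annulus between the two continuum hulls. The Russo–Seymour–Welsh estimates give $0<\Pi<1$. This proves the first tightness claim. The other two follow from Theorem 3.2(a), since the limit is compact and its measure has full support. Bounded values of $r$ cause no difficulty.

Put $\gamma=\sqrt{8/3}$, $Q=2/\gamma+\gamma/2$ and $\xi=\gamma/4$. As $\lambda\to\infty$, we zoom in at a typical point, and the surface converges locally in total variation to the $\gamma$-quantum cone [DMS21, Proposition 4.13].

In the cone, let $\mathbf h_u$ be the average of the field on the circle of radius $u$. Then $\mathbf h_u+Q\log u$ evolves in the time $\log u$ as a Brownian motion with drift $Q-\gamma$. Let $R(s)$ be the largest $u$ at which $\exp(\xi(\mathbf h_u+Q\log u))=s$. Adding a constant $b$ to the field multiplies distances by $e^{\xi b}$. By the scale invariance of the cone, the inner and outer Euclidean radii of the hull of radius $s$, divided by $R(s)$, have a law on $(0,\infty)^2$ that does not depend on $s$. Moreover,
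$$\frac{\log (R(K)/R(1))}{\log K}\ \xrightarrow[K\to\infty]{(\mathbb P)}\ \frac1{\xi(Q-\gamma)}=6 .$$
The annulus thus contains, and is contained in, round annuli with ratio of radii $K^{6+o(1)}$. A round annulus of ratio $x$ has limiting crossing probability $x^{-5/48+o(1)}$ [LSW02]. Hence $\Pi=K^{-5/8+o(1)}$ in probability. ∎

### 3.3 Noise sensitivity

*Proof of Proposition 3.1(2).* Slow the dynamics down to rate $c\ell^{-1/2}$. Given the map, let $\mathcal C(t)$ be the covariance of the crossing event at times $0$ and $t$. Let $\mathcal C_\varepsilon(t)$ be the same covariance for the dynamics of Theorem 3.2(b).

Flipping a vertex does not change whether that vertex is $\varepsilon$-pivotal. So both dynamics are reversible for $\mathbf P$, and both covariances are nonnegative and nonincreasing in $t$. The restricted dynamics has smaller jump rates, hence a smaller Dirichlet form. For a reversible generator $\mathcal L$ with Dirichlet form $\mathcal E$,
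$$\langle f,(\alpha-\mathcal L)^{-1}f\rangle=\sup_u\big(2\langle f,u\rangle-\alpha\|u\|^2-\mathcal E(u,u)\big).$$
Apply this to the centered indicator of the crossing event. For every $\alpha>0$ and every integer $i$, we get
$$(1-e^{-1})\,\mathcal C(1/\alpha)\le\int_0^\infty\alpha e^{-\alpha t}\mathcal C(t)\,dt\le\int_0^\infty\alpha e^{-\alpha t}\mathcal C_\varepsilon(t)\,dt\le\alpha i+\mathcal C_\varepsilon(i).$$

Let $r\to\infty$ and then $\varepsilon\to0$. By Theorem 3.2, $\mathbb E[\mathcal C_\varepsilon(i)]$ tends to the probability that both $\Gamma_0$ and $\Gamma_i$ cross, minus $\mathbb E[\Pi^2]$. By the ergodic theorem, the Cesàro means over $i$ of this difference tend to $0$. Choosing $i$, then $\varepsilon$, then $\alpha$, we can make $\limsup_r\mathbb E[\mathcal C(1/\alpha)]$ arbitrarily small. Since $\ell^{1/2}$ is of order $r$, this is the claim. ∎

### 3.4 Near-critical crossings

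Consider a Boltzmann triangulation with two disjoint simple black boundaries, of lengths $\ell$ and $l$. Let $G_p(\ell,l)$ be the annealed probability that they are joined by a black path when the inner vertices are black with probability $p$. The next lemma is proved in the appendix by means of Angel's exploration.

**Lemma 3.3.**

1. *If $l\to\infty$, $\ell/l$ stays in a compact subset of $(0,\infty)$ and $\delta\sqrt l\to0$, then $G_{1/2+\delta}(\ell,l)-G_{1/2}(\ell,l)\to0$.*
2. *In $T$ with parameter $1/2+\delta$, given $L_r=l\geq2$, the annealed probability that no infinite black path starts from a neighbor of $H_r$ is at most $C\sqrt{\log l}\,/(\delta\sqrt l)$.*

*Proof of Proposition 3.1(3).* Work in $M_\ell^\bullet$ and couple the parameters $1/2$ and $p=1/2+\delta_r$ monotonically. Let $D$ be the event that $H_r$ is joined to the boundary at parameter $p$ but not at $1/2$. By Lemma 3.3(1), the annealed probability of $D$ tends to $0$. So its quenched probability tends to $0$ in probability.

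Let $E$ be the event that $\mathsf{Cross}(r,Kr)$ holds at $p$ and $\mathsf{Cross}(r,Kr/2)$ fails at $1/2$. Let $E'$ be the event that, at $1/2$, $\mathsf{Circ}(Kr/2,Kr)$ holds and $H_{Kr/2}$ is joined to the boundary. Then $E\cap E'\subset D$.

Given both colorings on $H_{Kr/2}$, the events $E$ and $E'$ are increasing, and $E'$ is independent of the conditioning. The Harris inequality gives $\mathbf P(E)\le\mathbf P(D)/\mathbf P(E')$. By Section 3.2 and the Harris inequality, $1/\mathbf P(E')$ is tight. Hence $\mathbf P(E)\to0$ in probability. ∎

## 4 Uniform crossing estimates

Proposition 3.1 says nothing about the annuli at which $T$ is atypical. We handle them by covering with small good annuli, a device familiar from the study of Liouville quantum gravity metrics [GM21].

### 4.1 Good annuli around every vertex

Call a scale $s\in\{1,4,16,\dots\}$ *good* for the edge $e$ if the following conditions hold:

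- every vertex of $A_e(s,2s)$ is within distance $Ms$ of the origin of $e$;
- $A_e(s,2s)$ has at least $s^4/M$ vertices;
- $\mathbf P(\mathsf{Circ}_e(s,2s))\ge1/M$.

This event is determined by $A_e(s,2s)$. By Proposition 3.1(1), its probability for the root edge tends to $1$ as $M\to\infty$, uniformly in $s$. By Lemma 2.1(2), we can fix $M$ so large that, for all $1\le s\le s'$,
$$\mathbb P\big(\text{at most half of the scales in }[s,s']\text{ are good for the root}\big)\le C(s/s')^{10^6}.\tag{4.1}$$

Put $\kappa=1.001$ and fix $r$. For $r^{-1/\kappa}\le\varepsilon\le1$, say that a vertex $v$ is *$\varepsilon$-protected* if some edge within distance $\varepsilon^\kappa r/2$ of $v$ has a good scale in $[\varepsilon^\kappa r,\varepsilon r]$. The corresponding annulus then has four properties:

- it lies within distance $(M+1)\varepsilon r$ of $v$;
- it has volume at least $(\varepsilon^\kappa r)^4/M$;
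- it surrounds the ball of radius $\varepsilon^\kappa r/2$ around $v$;
- with $\mathbf P$-probability at least $1/M$, it contains a black cycle surrounding that ball.

In the following proofs we may assume that $\varepsilon$ is small, by enlarging $C$.

**Lemma 4.1.** *With probability at least $1-C\varepsilon^{500}$, every vertex of $B_{4r}$ is $\varepsilon$-protected.*

*Proof.* Let $u(\varepsilon)$ be the probability of failure. Let $\mathcal P_\varepsilon$ be the property of having no good scale in $[\varepsilon^\kappa r,\varepsilon r]$. By (4.1), $\mathbb P(\mathcal P_\varepsilon)\le C\varepsilon^{1000}$.

If $\varepsilon\le r^{-1/2}$, Lemma 2.2 with $N=1$ gives $u(\varepsilon)\le C(r^4\varepsilon^{1000})^{0.59}\le C\varepsilon^{500}$.

Otherwise, put $\varepsilon'=\varepsilon^{\kappa^2}$, so that $(M+1)\varepsilon'\le\varepsilon^\kappa/4$. Suppose that $v$ is $\varepsilon'$-protected but not $\varepsilon$-protected. Then every edge of the annulus protecting $v$ has property $\mathcal P_\varepsilon$, and there are at least $\varepsilon^{5}r^4$ such edges. Lemma 2.2 gives $u(\varepsilon)\le u(\varepsilon')+C\varepsilon^{500}$. Iterate this inequality until the first case applies. ∎

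An annulus around $v$ separates $v$ from infinity, but it may also enclose $\rho$. The next lemma controls this possibility. A sharper estimate for the lengths of separating cycles in quadrangulations is due to Le Gall & Lehéricy [LGL19].

**Lemma 4.2 (Bottlenecks).** *For $r^{-1/\kappa}\le\varepsilon\le1$, the probability that some cycle of diameter at most $\varepsilon r$ surrounds $\rho$ and meets $B_{4r}\setminus B_{r/8}$ is at most $C\varepsilon^{1.15}$.*

*Proof.* By Lemma 4.1, we may assume that all vertices of $B_{4r}$ are $\varepsilon$-protected. By (4.1), applied to $[\varepsilon^{0.0002}r,r/32]$, we may also assume that $|H_{r/16}|\ge\varepsilon^{0.001}r^4$.

A cycle as in the statement encloses $H_{r/16}$. Take a vertex of the cycle in $B_{4r}$, and the annulus protecting it. For each edge $e$ of this annulus, $H_{(M+3)\varepsilon r}(e)$ contains the cycle and its interior. So at least $N=\varepsilon^{4\kappa}r^4/M$ edges of $B_{5r}$ have the property
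$$\mathcal P:\quad|H_{(M+3)\varepsilon r}(e)|\ge\varepsilon^{0.001}r^4 .$$
By (F2), $\mathbb P(\mathcal P)\le C\varepsilon^{3.999\times1.49}$, so $r^4\,\mathbb P(\mathcal P)/N\le C\varepsilon^{1.95}$. Lemma 2.2 concludes the proof. ∎

### 4.2 The cost of gluing

Set $X_r=-\log\mathbf P(\mathsf{Circ}(r,2r))$, and
$$Y_r=-\log\mathbf P\big(\text{no white cycle surrounding }\rho\text{ meets }\mathfrak g\text{ at a distance in }[r,2r]\big).$$
Every cycle surrounding $\rho$ meets $\mathfrak g$. By duality and the Harris inequality,
$$-\log\mathbf P(\mathsf{Cross}(2^j,2^k))\le Y_{2^j}+\dots+Y_{2^{k-1}}.\tag{4.2}$$

**Proposition 4.3.** *We have $\sup_r\mathbb E[X_r^{1.1}+Y_r^{1.1}]<\infty$.*

*Proof.* We start with $Y_r$. Outside an event of probability $C\varepsilon^{1.15}$, all vertices of $B_{4r}$ are $\varepsilon$-protected, and no cycle in an annulus protecting a vertex of $\mathfrak g$ at distance in $[r,2r]$ surrounds $\rho$. Here we use Lemma 4.2 with $2(M+1)\varepsilon$ in place of $\varepsilon$.

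The relevant part of $\mathfrak g$ is covered by $C\varepsilon^{-\kappa}$ balls of radius $\varepsilon^\kappa r/2$ centered on it. Require a black cycle in the annulus protecting each center. A white cycle through one of the balls is then trapped inside a black cycle, so it cannot surround $\rho$. By the Harris inequality, $Y_r\le C\varepsilon^{-\kappa}\log M$.

This gives $\mathbb P(Y_r>x)\le Cx^{-1.15/\kappa}$ for $x\le Cr$. Also $Y_r\le(r+1)\log2$, as one sees by coloring this part of $\mathfrak g$ black. The bound for $Y_r$ follows.

We turn to $X_r$. Let $x\le r^3$ be large, and put $\varepsilon=x^{-1/100}$ and $\varepsilon'=\varepsilon^{\kappa^2}$. Outside an event of probability $Cx^{-5}$, all vertices of $B_{4r}$ are both $\varepsilon$-protected and $\varepsilon'$-protected.

Choose a maximal family of vertices of $\partial H_{3r/2}$ at mutual distances greater than $\varepsilon^\kappa r/2$. The annuli that $\varepsilon'$-protect them are disjoint. So the family has at most $Mx^{0.05}|B_{2r}|/r^4$ members.

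Require a black cycle in the annulus that $\varepsilon$-protects each member. These cycles enclose every vertex of $\partial H_{3r/2}$, and their interiors avoid $\partial H_{2r}$. Hence no white path crosses $A(r,2r)$, and $\mathsf{Circ}(r,2r)$ holds. It follows that $X_r\le Cx^{0.05}|B_{2r}|/r^4$, and (F2) gives $\mathbb P(X_r>x)\le Cx^{-1.3}$.

For $x>r^3$, use $X_r\le L_{2r}\log2$ and (2.1). ∎

By the Borel–Cantelli lemma, $X_{2^k}+Y_{2^k}=o(k)$ almost surely. Write
$$\pi_n=\pi(2^n),\qquad\pi_{k,n}=\mathbf P(\mathsf{Cross}(2^k,2^n)),$$
with $\pi_{k,n}=1$ when $k\ge n$. A path from $\rho$ to $\partial H_{2^{k-2}}$ and a crossing of $A(2^{k+1},2^n)$ are joined by the events
$$\mathsf{Circ}(2^{k-3},2^{k-2}),\qquad\mathsf{Cross}(2^{k-3},2^{k+2}),\qquad\mathsf{Circ}(2^{k+1},2^{k+2}).$$
Therefore, almost surely,
$$\pi_{k-2}\,\pi_{k+1,n}\le2^{o(k)}\pi_n\qquad\text{uniformly in }n\ge k.\tag{4.3}$$

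### 4.3 A uniform one-arm bound

**Lemma 4.4.** *There is $c_0>0$ such that, almost surely, the following holds for all large $r=2^k$. For every edge $e$ of $A(r/4,r)$, the hull $H_{r^{1/4}}(e)$ does not contain $\rho$, and*
$$\mathbf P\big(\text{a neighbor of the origin of }e\text{ is joined to }\partial H_{r^{1/4}}(e)\text{ by a black path}\big)\le r^{-c_0}.$$

*Proof.* Suppose that the hull contains $\rho$. Its boundary then has diameter at most $2r^{1/4}$, surrounds $\rho$, and meets $\mathfrak g$ at a distance between $r/5$ and $2r$. Lemma 4.2 with $\varepsilon=r^{-1/2}$ and the Borel–Cantelli lemma exclude this for large $k$.

By (F2), eventually $|H_r|\le r^5$, so that $H_r\subset B_{r^5}$. Apply (4.1) and Lemma 2.2, with radius $r^5$ and $N=1$. Eventually, for every edge of $H_r$, more than half of the scales in $[1,r^{1/4}/2]$ are good. Each good annulus contains a white surrounding cycle with probability at least $1/M$, independently of the others. ∎

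## 5 Proofs of the main results

### 5.1 The quenched exponents

*Proof of Theorem 1.1.* Fix a small $\varepsilon>0$, and let $K$ be a large power of $2$.

*Upper bounds.* Put $\delta_k=K^{-(1+\varepsilon)k}$ and
$$Z_k=\min\big(\log K,\ -\log\mathbf P_{1/2+\delta_k}(\mathsf{Cross}(K^k,K^{k+1}))\big).$$
By Proposition 3.1(1) and (3), $\liminf_k\mathbb EZ_k\ge(5/8-\varepsilon)\log K$ if $K$ is large. Crossings of disjoint annuli are independent given $T$. By Lemma 2.1(1), almost surely, for every fixed $j$ and all large $n$,
$$\mathbf P_{1/2+\delta}(\mathsf{Cross}(K^j,K^{n+1}))\le K^{-(5/8-2\varepsilon)n}\qquad\text{for all }0\le\delta\le\delta_n.\tag{5.1}$$
Since $\varepsilon$ is arbitrary, $\pi(r)\le r^{-5/8+o(1)}$ and $\theta(1/2+\delta)\le\delta^{5/8+o(1)}$.

*Lower bound on $\pi$.* Put
$$W_k=-\log\mathbf P(\mathsf{Cross}(K^k/2,K^{k+1}))+X_{K^k/2}.$$
By (4.2) and Proposition 4.3, $W_k/\log K$ is bounded in $L^{1.1}$, uniformly in $k$ and $K$. By uniform integrability and Proposition 3.1(1), $\limsup_k\mathbb EW_k\le(5/8+\varepsilon)\log K$ if $K$ is large.

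Suppose that $H_K$ is black and that the crossings and cycles defining $W_1,\dots,W_n$ all exist. Then $\rho\leftrightarrow\partial H_{K^{n+1}}$. The Harris inequality and Lemma 2.1(1) give $\pi(K^{n+1})\ge K^{-(5/8+2\varepsilon)n}$ for large $n$. Thus $\pi(r)\geq r^{-5/8+o(1)}$.

*Lower bound on $\theta$.* Let $r=2^k$ and $\delta=r^{-1+\varepsilon}$. By (2.1), $L_r\ge r^{2-\varepsilon}$ outside an event of probability $Cr^{-3\varepsilon/2}$. Apply Lemma 3.3(2), Markov's inequality and the Borel–Cantelli lemma. For large $k$, an infinite black path starts from a neighbor of $H_r$ with $\mathbf P_{1/2+\delta}$-probability at least $1/2$. Gluing with a cycle in $A(r,2r)$ gives
$$\theta(1/2+\delta)\ge\tfrac12\,e^{-X_r}\pi(2r)=r^{-5/8+o(1)}.$$
Use the monotonicity of $\theta$, and let $\varepsilon\to0$. ∎

### 5.2 Two-time correlations

Let $f_n$ be the indicator of $\{\rho\leftrightarrow\partial H_{2^n}\}$. In terms of its Fourier–Walsh coefficients,
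$$c_n(t):=\mathbf E[f_n(\omega_0)f_n(\omega_t)]=\sum_S\widehat f_n(S)^2e^{-t|S|},$$
where $|S|$ now denotes the cardinality of a set of vertices. Put $R_n(t)=c_n(t)/\pi_n^2$.

**Proposition 5.1.** *Almost surely, $\sup_nR_n(t)\le t^{-5/8+o(1)}$ as $t\downarrow0$.*

We first prove a version with a loss that depends on $n$.

**Lemma 5.2.** *Almost surely, for every $\varepsilon>0$ there is $C(T,\varepsilon)<\infty$ such that $R_n(t)\le C(T,\varepsilon)\,2^{\varepsilon n}t^{-5/8}$ for all $n$ and all $t\in(0,1]$.*

*Proof.* Put $r=2^n$. If $r\le t^{-1/(1-\varepsilon)}$, then $R_n\le1/\pi_n$, and Theorem 1.1 gives the bound with $O(\varepsilon)$ in place of $\varepsilon$.

Otherwise, put $t_k=K^{-(1-\varepsilon)k}$. Let $Z'_k$ be the minimum of $2\log K$ and of minus the logarithm of the quenched probability that $\mathsf{Cross}(K^k,K^{k+1})$ holds at both times $0$ and $t_k$. By Proposition 3.1(1) and (2), $\liminf_k\mathbb EZ'_k\ge(5/4-\varepsilon)\log K$ if $K$ is large.

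Two-time probabilities decrease with the time lag. We may therefore bound the annuli with $t_k\le t$ using $Z_k'$, and the earlier ones using $Z_k$. Lemma 2.1(1) gives
$$c_n(t)\le C(T,\varepsilon)\,r^{O(\varepsilon)}\,t^{5/8}\,(rt)^{-5/4}.$$
Divide by $\pi_n^2=r^{-5/4+o(1)}$ and rename $\varepsilon$. ∎

To remove the loss, we use the following form of the revealment inequality of Schramm & Steif [SS10]. The proof is theirs.

**Lemma 5.3.** *Let $g$ be a real function of finitely many fair bits, determined by an algorithm that queries them one at a time. Suppose that each bit in a set $V$ is queried with probability at most $\eta$. Then, for $d\ge1$,*
$$\sum_{S\subset V,\ |S|=d}\widehat g(S)^2\le d\,\eta\,\|g\|_2^2 .$$

*Proof.* Let $G$ be the part of the Fourier expansion of $g$ carried by these sets $S$. Let $J$ be the queried set, and let $G'$ be the conditional mean of $G$ given the queried bits and their values. Then $\|G\|_2^2=\mathbf E[gG']\le\|g\|_2\|G'\|_2$.

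As a polynomial in the unqueried bits, $G$ has constant term $G'$. Its terms of degree $d$ are those with $S\cap J=\varnothing$. Hence
$$\|G\|_2^2\ge\|G'\|_2^2+\sum_S\widehat G(S)^2\,\mathbf P(S\cap J=\varnothing),$$
which gives $\|G'\|_2^2\le d\eta\|G\|_2^2$. ∎

*Proof of Proposition 5.1.* Let $a=\min(c_0/6,1/4)$. For small $t$, let $i$ be the least integer with $2^i\ge t^{-2/a}$, and take $n>i$.

Let $\mathbf E_k$ denote conditional expectation given the colors in $H_{2^k}$. Let $N_j$ be the operator that runs the dynamics for time $t/2$ on $H_{2^j}$ only. For $j\le\min(k,n)$ we have $0\le\mathbf E_kf_n\le f_j\,\pi_{k,n}$. Therefore
$$\sum_{S\subset H_{2^k}}\widehat f_n(S)^2e^{-t|S\cap H_{2^j}|}=\|N_j\mathbf E_kf_n\|_2^2\le c_j(t)\,\pi_{k,n}^2.\tag{5.2}$$
In particular, the sets $S\subset H_{2^i}$ contribute at most $c_i(t)\pi_{i,n}^2$ to $c_n(t)$.

Now fix $k$ with $i<k\le n$, and put $r=2^k$ and $m=\lceil r^a\rceil$. Consider the sets $S$ contained in $H_r$ but not in $H_{r/2}$. We distinguish two cases.

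*Case 1: $S$ has more than $m$ points in $A(r/4,r)$.* By (5.2), these sets contribute at most $e^{-tm}c_{k-2}(t)\pi_{k,n}^2$. The choice of $i$ ensures that $tm\ge r^{a/2}$.

*Case 2: $S$ has at most $m$ points in $A(r/4,r)$.* Divide $A(r/4,r/2)$ into $m+1$ annuli $A(s,s')$, each of width at least $r^{1/2}$. The set $S$ misses one of them. Fix such an annulus, and put
$$U=A(s,2r),\qquad V=A(s',r).$$
For the sets that miss $A(s,s')$, the intersection $S\cap U$ is a nonempty subset of $V$ with at most $m$ points.

Consider the following algorithm. It queries the vertices of $U$ that are adjacent to $H_s$ or lie on $\partial H_{2r}$. It then repeatedly queries the neighbors in $U$ of the black vertices found so far. Whatever the colors outside $U$, the result determines $f_n$. So, for fixed colors in $H_s$, it determines the function $g=N_{k-2}\mathbf E_{k+1}f_n$ of the colors in $U$.

A vertex $v\in V$ is queried only if a black path joins one of its neighbors to $H_{s+1}$ or to $\partial H_{2r}$. Both sets are at distance greater than $r^{1/4}$ from $v$. The first is connected and contains $\rho$, and the second is connected to infinity away from $v$. By Lemma 4.4, both lie outside the hull of radius $r^{1/4}$ around $v$, and $v$ is queried with probability at most $r^{-c_0}$.

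Apply Lemma 5.3 to $g$ for $d=1,\dots,m$. Average over the colors in $H_s$, use (5.2), and sum over the $m+1$ annuli. The sets in Case 2 contribute at most
$$(m+1)\,m^2\,r^{-c_0}\,c_{k-2}(t)\,\pi_{k+1,n}^2 .$$

We now add the contributions and divide by $\pi_n^2$. By (4.3), and since $\pi_{k,n}\le\pi_{k+1,n}$, we obtain for small $t$
$$R_n(t)\le2^{o(i)}R_i(t)+\sum_{k=i+1}^n2^{-c_0k/3}R_{k-2}(t),$$
where the $o(i)$ does not depend on $n$. The coefficients in the sum add up to at most $1/2$ when $t$ is small. By induction on $n$,
$$\sup_nR_n(t)\le2^{o(i)}\max_{j\le i}R_j(t).$$
Since $2^i\le2t^{-2/a}$ and $a$ is a fixed constant, Lemma 5.2 completes the proof. ∎

### 5.3 The dimension of the set of exceptional times

*Proof of Theorem 1.2.* Fix $T$ outside a null set. Given the preceding estimates, the argument is the standard one of [HPS97, SS10].

*Upper bound.* The vertices that are black at some time in an interval of length $\delta$ form a percolation with parameter at most $1/2+\delta$. Fix $j$. By (5.1), the probability that an infinite black cluster meets $H_j$ at some time in this interval is at most $\delta^{5/8+o(1)}$.

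Thus the expected number of dyadic intervals of length $\delta$ in $[0,1]$ that contain such a time is at most $\delta^{-3/8+o(1)}$. These times have Hausdorff dimension at most $3/8$. Take a countable union over $j$ and over unit time intervals.

*Lower bound.* Let $0<d<3/8$, and put $\mu_n(dt)=f_n(\omega_t)\,dt/\pi_n$ on $[0,1]$. Its expected total mass is $1$. By Proposition 5.1 and the monotonicity of $R_n(t)$ in $t$,
$$\sup_n\ \mathbf E\iint\frac{\mu_n(ds)\,\mu_n(dt)}{|t-s|^{d}}=\sup_n\int_0^1\!\!\int_0^1\frac{R_n(|t-s|)}{|t-s|^d}\,ds\,dt<\infty .$$
This also bounds the second moment of the mass. By the Paley–Zygmund and Markov inequalities, with positive probability infinitely many $\mu_n$ have mass at least $1/2$ and $d$-energy at most a fixed constant.

A weak limit along this subsequence is a nonzero measure of finite $d$-energy. It is supported on the intersection over $n$ of the closures of the sets $\{t:f_n(\omega_t)=1\}$. Apart from the countably many update times, every point of this intersection is exceptional. By Frostman's lemma, the exceptional times have dimension at least $d$ with positive probability.

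The dynamics is ergodic under time shifts, so the same holds almost surely on the whole time axis. Let $d\uparrow3/8$. ∎

## 6 Comments

### 6.1 The role of the critical window

The general bound $\theta(1/2+\delta)\le\delta^{5/8+o(1)}$ gives the upper bound in Theorem 1.2. The annealed exponent would only give $1/2$, which is therefore not the dimension.

For the lower bound, it is essential that Proposition 3.1(2) holds down to times of order $1/r$. The revealment method enters only at the much larger scales $r\ge t^{-2/a}$, where any positive exponent $c_0$ suffices.

### 6.2 Conjectures

The following two statements are not proved here. First, the Brownian motion with drift in Section 3.2 suggests that, for every $q>0$,
$$\mathbb E[\pi(r)^q]=r^{\,1-\sqrt{1+5q/4}\,+o(1)}.$$
This gives the annealed exponent $1/2$ at $q=1$, and its slope at $q=0$ gives the quenched exponent $5/8$.

Second, we expect that every arm event with Euclidean exponent $\alpha$ has quenched probability $r^{-6\alpha+o(1)}$ on the UIPT. For arms of both colors, the gluing in Section 4 would have to be replaced by a quenched separation of arms.

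## Appendix: proof of the technical lemmas

### A.1 Proof of Lemma 2.1

The function $g_m$ is bounded and analytic outside $[1,\infty)$. Just above the point $1+y^2$ of the cut, it takes the value $g=1-(m+i/y)^{-2}$. Cauchy's formula gives
$$[x^l]\,g_m(x)^q=\frac2\pi\int_0^\infty\frac{\operatorname{Im}(g^q)\,y\,dy}{(1+y^2)^{l+1}},\qquad\text{and also}\qquad h(l)=\frac2\pi\int_0^\infty\frac{dy}{(1+y^2)^{l+1}}.$$
We have $|g-1|\le m^{-2}$ and $\operatorname{Im}g=2my^3/(1+m^2y^2)^2\le2/(m^3y)$. Moreover $g=1-m^{-2}+O(m^{-3}y^{-1})$ when $my\ge1$. Write
$$\operatorname{Im}(g^q)=q\operatorname{Im}g\int_0^1\operatorname{Re}\big[(\operatorname{Re}g+iu\operatorname{Im}g)^{q-1}\big]\,du .$$
This yields $|\operatorname{Im}(g^q)|\le2qm^{-3}y^{-1}e^{q/m^2}$, and
$$\operatorname{Im}(g^q)=\frac{2q}{m^3y}\Big(e^{-q/m^2}+O\big(e^{Cq/m^2}((my)^{-1/2}+m^{-2})\big)\Big).$$
Integrating and using (F1), we get
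$$\mathbb P(L_{r+m}=q\mid L_r=l)\le2q\,h(q)\,m^{-3}e^{q/m^2},\tag{A.1}$$
$$\mathbb P(L_{r+m}=q\mid L_r=l)=2q\,h(q)\,m^{-3}\Big(e^{-q/m^2}+O\big(e^{Cq/m^2}(\sqrt l/m)^{1/2}\big)\Big).\tag{A.2}$$

*Proof of (1).* Let $R=r+m\ge2r$. Compare (A.2) with (2.1) for $q\le cR^2\log(R/r)$, where $c$ is small. The larger values of $q$ have total mass at most $C(r/R)^{c'}$ under (2.1). Hence the expected total variation distance between the law of $L_R$ given $L_r$ and its unconditional law is at most $C(r/R)^{c''}$.

By the Markov property, the variables $\tilde X_k=\min(X_k,k)$ satisfy, for $j,k\le n$,
$$|\operatorname{Cov}(\tilde X_j,\tilde X_k)|\le C\min\big(n^{0.9},\,n^2e^{-c|j-k|}\big).$$
So $\operatorname{Var}(\sum_{k\le n}\tilde X_k)\le Cn^{1.9}\log n$. Chebyshev's inequality gives the law of large numbers along $n=j^{20}$. It extends to all $n$ because the terms are nonnegative with bounded means. Finally, $\sum_k\mathbb P(X_k>k)<\infty$ and $\mathbb E[X_k-\tilde X_k]\to0$.

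*Proof of (2).* We claim that, whenever $r_{j+1}\ge2r_j$ for all $j$,
$$\mathbb E\exp\Big(\sum_{j=1}^n\frac{L_{r_j}}{20r_j^2}\Big)\le3^n.\tag{A.3}$$
Put $z_j=1+1/(10r_j^2)$ and $r_0=0$. In the coordinate $u=(1-x)^{-1/2}$, the map $g_m$ is the translation by $m$. Also $\sum_qh(q)x^q=u$. By (F1), $\mathbb E\prod_jz_j^{L_{r_j}}$ is the derivative at $u=1$ of the composition, for $j=1,\dots,n$, of the translation by $r_j-r_{j-1}$ followed by
$$u\longmapsto u\,\big(z_j-(z_j-1)u^2\big)^{-1/2}.$$
If $1\le u\le2r_j$, the last map has value at most $3r_j$ and derivative at most $3$. The next translation then gives a value at most $2r_{j+1}$. The claim follows by induction.

On $\bigcap_{j\in J}E_j$, one of two things happens. Either at least half of the $j\in J$ have $L_{4^j}>b\,16^j$, or at least half have $L_{4^j}\le b\,16^j$.

By (A.3), the first alternative has probability at most $(3e^{-b/40})^{\#J}$. For the second, (A.1), (2.1) and the Markov property give
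$$\mathbb P\big(E_j\cap\{L_{4^j}\le b\,16^j\}\ \big|\ H_{4^j/2}\big)\le Ce^{Cb}\varepsilon .$$
So it has probability at most $2^{\#J}(Ce^{Cb}\varepsilon)^{\#J/2}$ for small $\varepsilon$. Choose $b$ large and then $\varepsilon$ small. ∎

### A.2 Proof of Lemma 3.3

We peel from the boundary of length $l$, as in [Ang03]. The current boundary always consists of a black arc of $B$ vertices, all joined to the initial boundary, and a white arc of $W$ vertices. At each step, we reveal the triangle on the edge that follows the black arc. If this triangle meets the other boundary, there is a black crossing. If the black arc is swallowed first, there is none.

The transition probabilities are as follows [CLG17, LGMD24]. Put
$$\mathfrak h_\ell(j)=\frac{j\,h(j)}{\ell+j}\,\mathbf 1_{j\ge1},$$
and put $\mathfrak h_\infty(j)=j\,h(j)\mathbf 1_{j\ge1}$ for the UIPT. From perimeter $j$, a new vertex appears with probability $\nu_1\mathfrak h_\ell(j+1)/\mathfrak h_\ell(j)$. On each given side, $k\ge0$ vertices are swallowed with probability $\nu_{-k}\mathfrak h_\ell(j-k)/\mathfrak h_\ell(j)$. The weights satisfy
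$$\nu_1+2\sum_{k\ge0}\nu_{-k}=1,\qquad\nu_1=2\sum_{k\ge0}k\,\nu_{-k},\qquad\nu_{-k}\sim ck^{-5/2}.$$

Let $(U,V)$ be the random walk started at $(0,0)$ whose steps are $(1,0)$, $(0,1)$, $(-k,0)$ and $(0,-k)$, with respective weights $p\nu_1$, $(1-p)\nu_1$, $\nu_{-k}$ and $\nu_{-k}$. Put
$$W_n=V_n-\min_{m\le n}V_m,\qquad B_n=l+U_n+\min_{m\le n}V_m,\qquad\zeta=\inf\{n:B_n\le0\}.$$
The minimum accounts for the steps that swallow the whole white arc and then part of the black arc. The factors $\mathfrak h_\ell$ telescope, so that
$$1-G_p(\ell,l)=\mathbb E\big[\mathfrak h_\ell(B_\zeta+W_\zeta)\big]/\mathfrak h_\ell(l).\tag{A.4}$$
With $\ell=\infty$, the right side is the probability to be bounded in (2).

*Proof of (1).* Take $p=1/2+\delta$, and rescale time by $l^{3/2}$ and space by $l$. The drift is $O(\delta\sqrt l)\to0$. So $(U,V)$ converges to a pair of independent centered $3/2$-stable processes with negative jumps, just as for $p=1/2$.

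In the limit, $\zeta$ is finite, and $\inf_{[0,\zeta+\varepsilon]}B<0$ for every $\varepsilon>0$. This holds because $U$ immediately takes negative values and the running minimum of $V$ is nonincreasing. If $B_{\zeta-}=0$, there is almost surely no jump at $\zeta$, by quasi-left-continuity. Thus $B_\zeta+W_\zeta$ is an almost surely continuous functional of the limit path.

Along a subsequence with $\ell/l\to b\in(0,\infty)$, the functions $x\mapsto\mathfrak h_\ell(\lfloor lx\rfloor)/\mathfrak h_\ell(l)$ converge uniformly to the bounded continuous function $\sqrt{x_+}\,(b+1)/(b+x_+)$. So (A.4) has the same limit for both parameters.

*Proof of (2).* We have $\mathfrak h_\infty(j)\asymp\sqrt j$ and $B_\zeta\le0$. It is therefore enough to show that $\mathbb E\sqrt{W_\zeta}\le C\sqrt{\log l}\,/\delta$.

The time $\zeta$ is at most the first time at which $l+U+V\le0$. The walk $U+V$ is centered, its law does not depend on $p$, and it is attracted to a stable law with positivity parameter $2/3$. Standard fluctuation theory gives $\mathbb P(\zeta>N)\le ClN^{-1/4}$.

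Next, $\mathbb E e^{\beta V_1}=1-\beta\delta\nu_1+O(\beta^{3/2})\le1$ for $\beta=c\delta^2$. Hence $\mathbb P(W_n\ge x)\le e^{-\beta x}$ for every $n$. Taking $N=\lceil e^{\beta x/2}\rceil$, we obtain
$$\mathbb P(W_\zeta\ge x)\le ClN^{-1/4}+Ne^{-\beta x}\le Cl\,e^{-\beta x/8}.$$
Integrating this bound, truncated at $1$, gives the claim. ∎
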